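\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{Embedding Trees and Minor-Free Metrics\\ in Fixed Dimension via Sparse Slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge2$ be fixed. Every embedding of an $n$-vertex star into $\R^d$ has distortion $\Omega(n^{1/d})$. For trees with arbitrary edge lengths, the best known upper bound has been Gupta's $O(n^{1/(d-1)})$ from 1999. In the plane this is no better than the bound for general metrics.

We close the gap in the exponent, for trees and for much larger classes. First, every weighted tree embeds into $\R^d$ with distortion $O(n^{1/d}\log^8n)$. Second, weighted graphs of bounded treewidth embed with distortion $n^{1/d+o(1)}$ for $d\ge3$, and so do weighted planar and minor-free graphs for $d\ge5$.

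Both constructions use sparse slabs, as does a separator argument of Hoffmann, Kusters and Miltzow. We first choose some of the coordinates so that every thin slab meets few disjoint balls, and then arrange these balls inside their slab.
\end{abstract}

\section{Introduction}

Let $(X,\rho)$ be a metric space with $n$ points. A map $f\colon X\to\R^d$ has \emph{distortion} at most $D$ if, after scaling, $\rho(x,y)/D\le|f(x)-f(y)|\le\rho(x,y)$ for all $x,y\in X$. We regard $d$ as a constant. A packing argument shows that a star with unit edges needs distortion $\Omega(n^{1/d})$. Matou\v{s}ek~\cite{Mat} proved that $O(n^{2/d}\log^{3/2}n)$ suffices for every metric when $d\ge3$, and that this exponent is optimal for even $d$.

For the shortest-path metric of a weighted tree, Gupta~\cite{Gup} obtained distortion $O(n^{1/(d-1)})$. To our knowledge it has remained open, for every $d\ge2$, where between $1/d$ and $1/(d-1)$ the correct exponent lies. We show that it is $1/d$, and that excluded minors lead to the same exponent in slightly higher dimension. All graphs are connected and have positive edge lengths.

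\begin{theorem}\label{thm:tree}
For every fixed $d\ge2$, every weighted tree on $n$ vertices embeds into $\R^d$ with distortion $O(n^{1/d}\log^{6+4/d}n)$.
\end{theorem}

\begin{theorem}\label{thm:minor}
Fix a graph $\Gamma$, a dimension $d\ge5$ and $\eps>0$. Every weighted $\Gamma$-minor-free graph on $n$ vertices embeds into $\R^d$ with distortion $O(n^{1/d+\eps})$. If $\Gamma$ is planar, that is, for graphs of bounded treewidth, the same holds for all $d\ge3$.
\end{theorem}

\noindent The star shows that both exponents are optimal, in Theorem~\ref{thm:minor} for every class that contains all stars. We do not remove the lower-order factors.

Sparse slabs appear in the theorem of Hoffmann, Kusters and Miltzow~\cite{HKM} that $n$ disjoint unit balls in $\R^d$ have a balanced separating hyperplane that meets $O(n^{(d-1)/d})$ of them. Their proof bounds the volume of an intersection of slabs with independent normals, and deduces that some candidate direction contains a sparsely populated slab.

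We also use sparse slabs, but to build a packing instead of cutting one. An embedding with distortion $D$ has to place disjoint unit balls in a region of width about $D$. Suppose that one coordinate has been chosen so that every unit slab receives about $n/D$ balls. The other coordinates offer room for $D^{d-1}$ balls. The two numbers agree when $D=n^{1/d}$, and their common value is the separator bound $n^{(d-1)/d}$. Unlike a separator, an embedding needs \emph{all} slabs to be sparse, at all scales. We achieve this by bending the slabs and applying a volume bound in the space of bending parameters (Lemmas~\ref{lem:sparse} and~\ref{lem:sparse2}).

\paragraph{Related work.}
Babilon, Matou\v{s}ek, Maxov\'a and Valtr~\cite{BMMV} embed trees with \emph{unit} edge lengths into the plane with distortion $O(\sqrt n)$. Bateni, Demaine, Hajiaghayi and Moharrami~\cite{BDHM} extend this to unweighted outerplanar graphs, and show that planar graphs may need $\Omega(n^{2/3})$. Ultrametrics embed into $\R^d$ with distortion $O(n^{1/d})$~\cite{BCIS}. These bounds are surveyed in~\cite{MS}. For weighted planar graphs, or graphs of bounded treewidth, we know of no published exponent below the general $2/d$ when $d\ge3$. Theorem~\ref{thm:minor} fails in the plane, where subdivisions of a fixed nonplanar graph need linear distortion~\cite{Mat}.

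Directions in which every line meets few of $n$ disjoint disks go back to Alon, Katchalski and Pulleyblank~\cite{AKP}. Drawing the paths of a tree in separated directions is Gupta's method, and Lemma~\ref{lem:dir} is a version of it adapted to our needs. For Theorem~\ref{thm:minor} we use the light maps of Cheeger and Kleiner~\cite{CK}, a theorem of David~\cite{Dav} that constructs them, and Liu's bound on the Nagata dimension of minor-free metrics~\cite{Liu}. The scheme of spreading at random and then perturbing locally comes from the thick embeddings of Gromov and Guth~\cite{GG}. Naor and Neiman~\cite{NN} earlier used the local lemma scale by scale to construct embeddings.

\paragraph{Organization.}
Section~\ref{sec:tree} proves Theorem~\ref{thm:tree}. Section~\ref{sec:minor} proves a general embedding theorem for spaces with a light map and derives Theorem~\ref{thm:minor} from it. The two sections are independent and have their own notation. Throughout, $n$ is sufficiently large and $|\cdot|$ is the maximum norm, which affects distortions by a constant factor only.

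\section{Embedding trees in $\R^d$}\label{sec:tree}

Let $T$ be a rooted tree with $n$ vertices, edge lengths $\ell_e$ and metric $\rho$. At every inner vertex call one child with the most descendants \emph{heavy} and the others \emph{light}. This partitions the vertices into descending \emph{heavy paths}~\cite{ST}. We count the edge above the top vertex of a heavy path among its edges. The path from the root to a vertex, its \emph{root path}, uses edges of at most $L:=\lceil\log_2n\rceil+1$ heavy paths. Put
\[
p=d-1,\qquad K=30L^3,\qquad Q=8K+1,\qquad D=C_0(nL^4)^{1/d},\qquad M=\frac{D}{8QL},
\]
where $C_0$ is a large constant depending on $d$.

A \emph{branch} of a heavy path $H$ is the subtree rooted at a light child of a vertex of $H$, together with the edge that attaches it. We list the branches of $H$ from bottom to top, breaking ties arbitrarily. A \emph{bundle} is a set of branches of one heavy path, its \emph{spine}, with at most $M$ vertices in total.

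\paragraph{Overview of the construction.}
We choose disjoint bundles. For a vertex $x$ in a bundle, let $b(x)$ be its distance from the spine. For all other vertices let $b(x)=0$. Every edge $e$ receives a vector $u_e\in[0,D]^p$ and a \emph{stretch} $\theta_e\in[1,2]$. Number the coordinates of $\R^d$ from $0$ to $p$ and set
\begin{equation}\label{eq:f}
\varphi(x)=\sum_{e\text{ on the root path of }x}\theta_e\ell_e\,(D,u_e),\qquad
f(x)=\varphi(x)+h(x)\,(0,1,0,\dots,0).
\end{equation}
The vectors $u_e$ separate all pairs that do not lie in a common bundle. The stretches make the slabs of the coordinate $t:=\varphi_0$ sparse within each bundle. The correction $h$ then puts the few occupants of each slab into different lanes.

\paragraph{How to choose the directions.}

\begin{lemma}\label{lem:dir}
There are disjoint bundles and vectors $u_e\in[0,D]^p$ with the following properties.
\begin{enumerate}[(i)]
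\item All edges of a bundle have the same vector $u$. The edges of its spine belong to no bundle and have a common vector $u'$ with $u_1-u'_1\ge\frac12$.
\item Suppose that $x$ and $y$ are not in a common bundle and neither is an ancestor of the other. Consider the two paths from their lowest common ancestor to $x$ and to $y$. There are $i$ and $c$ such that $u_{e,i}\le c$ on one path and $u_{e,i}\ge c+\frac12$ on the other.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{box} is a product of $p$ nonempty intervals of integers. Its volume is its cardinality, and its \emph{corner} is its coordinatewise smallest point. For a large constant $C$ put
\[
V(a)=1\quad(a\le1),\qquad V(a)=Ca\,(3-a^{-1/p})\quad(a>1).
\]
We use a recursive procedure. Its input is a list of consecutive branches of one heavy path, with $w$ vertices in total, and a box of volume at least $V(w/M)$. To begin, give the vector $0$ to the heavy path of the root. Pass on all its branches, together with a cube of corner $0$ and side $O((n/M)^{1/p})$. Since $n/M=O(D^p/C_0^d)$, this side is at most $D$ if $C_0$ is large.

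If $w\le M$, the list becomes a bundle, and its edges get the corner of the box plus $(\frac12,\dots,\frac12)$. Otherwise choose a branch $T^*$ such that the sublists $S_1$ before it and $S_5$ after it have at most $w/2$ vertices each. Let $H^*$ be the heavy path at the top of $T^*$. Split the branches of $H^*$ in the same way into $S_2,S_3,S_4$, where $S_3$ has at most one branch. As that branch is rooted at a light child, all five lists have at most $w/2$ vertices.

Cut the box across its longest side into five boxes and assign them to $S_1,\dots,S_5$ in increasing order. Empty lists also get a box. Give the corner of the second box to the edges of $H^*$, and recurse on the five lists.

We check that the volume suffices. Let $a=w/M$. The five lists require a total volume of at most
\[
5+Ca\bigl(3-(a/2)^{-1/p}\bigr)=5+V(a)-C(2^{1/p}-1)\,a^{1-1/p}.
\]
In a box of volume $v$, a slice of thickness one across the longest side has volume at most $v^{1-1/p}$. So rounding to whole slices wastes at most $5v^{1-1/p}$. The function $v-5v^{1-1/p}$ increases for $v\ge5^p$, and $2C\le V(a)\le3Ca$. It is therefore enough that $5+5(3Ca)^{1-1/p}\le C(2^{1/p}-1)a^{1-1/p}$, which holds for large $C$.

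The vector $o$ of a heavy path $H$ outside the bundles is coordinatewise at most every point of the boxes used for its branches. This gives~(i).

In~(ii), the lowest common ancestor lies on such a path $H$. Suppose first that $x$ is on $H$ and $y$ is in a branch $T'$. Either $T'$ ends up in a bundle or it is chosen as $T^*$ at some step. Its vectors exceed $o$ by at least $\frac12$, in every coordinate in the first case and in the coordinate of the cut in the second.

Otherwise $x$ and $y$ lie in different branches $T'$ and $T''$ of $H$, say with $T'$ listed first. They are not in a common bundle, so some cut separates them. In the coordinate of this cut there is an integer $z$ such that $o$ and the vectors of $T'$ are at most $z+\frac12$, while the vectors of $T''$ are at least $z+1$. The path to $x$ uses only $H$ and $T'$, and the path to $y$ uses only $T''$.
\end{proof}

\paragraph{How to make the slabs sparse.}
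Outside the bundles we put $\theta_e=1$. Inside them, all edges of a heavy path get the same stretch. These stretches are the bending parameters.

\begin{lemma}\label{lem:sparse}
The stretches can be chosen so that the following holds for every $s>0$. If $Z$ is a set of vertices of one bundle with $b\ge s$ on $Z$, with pairwise distances at least $2s$, and with $\diam t(Z)\le2Qs$, then $|Z|\le K$.
\end{lemma}

\begin{proof}
Choose the stretches independently and uniformly from $[1,2]$. Let $Z'$ be a set of $L+1$ vertices of one bundle. A heavy path of the bundle is \emph{private} to $x\in Z'$ if it has no edge on the root path of any other vertex of $Z'$. Let $a=a(Z')$ be the largest number such that every $x\in Z'$ has a private path that covers length at least $a$ of its root path. Call $Z'$ \emph{bad} if such an $a>0$ exists and $\diam t(Z')\le2QLa$.

Fix all stretches except those of these $L+1$ private paths. The values $t(x)$, $x\in Z'$, are then independent, and each is uniform on an interval of length at least $Da$. Once one of them is known, a bad set confines the other stretches to an intersection of $L$ orthogonal slabs of width at most $4QL/D$. So $Z'$ is bad with probability at most $(4QL/D)^L$. There are at most $nM^L$ sets $Z'$, and $nM^L(4QL/D)^L=n2^{-L}\le\frac12$. Fix stretches for which no set is bad.

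Now suppose that $Z$ is as in the statement and $|Z|>K$. View edges as segments and extend $t$ linearly to them. For $x\in Z$, consider the first $s$ units of the path from $x$ to the root. These segments lie in the bundle and have disjoint interiors. The segment of $x$ shares length at least $s/L$ with some heavy path $H_x$. Let $\hat x$ be the lower end of the shared part, so that $0\le t(x)-t(\hat x)\le2Ds$.

Among vertices with the same path $H_x$, the values $t(\hat x)$ differ by at most $2Ds+2Qs\le4Ds$. So the points $\hat x$ lie in a piece of $H_x$ of length $4s$. They are at least $s/L$ apart, so there are at most $5L$ of them. Hence more than $6L^2$ vertices of $Z$ have pairwise different paths $H_x$.

On these vertices draw an arc from $x'$ to $x\ne x'$ if $H_x$ has an edge on the root path of $x'$. All out-degrees are at most $L$, so the underlying graph is $(2L+1)$-colorable. It therefore has an independent set $Z'$ of size $L+1$. Each $H_x$ is private to $x\in Z'$, so $a(Z')\ge s/L$. Thus $Z'$ is bad, a contradiction.
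\end{proof}

\paragraph{How to assign the lanes.}
For a bundle with vector $u$, define $g=\varphi_1-(u_1/D)\,t$. By Lemma~\ref{lem:dir}(i), the function $g$ is constant on every branch of the bundle, and it decreases at rate at least $\frac12$ along the spine. Since $0\le u_1\le D$, any two vertices $x,y$ of the bundle satisfy
\begin{equation}\label{eq:shear}
|f(x)-f(y)|\ge\max\Bigl\{|t(x)-t(y)|,\ \tfrac12\,|(g+h)(x)-(g+h)(y)|\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:lanes}
There is a function $h$ with $0\le h\le b/100$ that changes by at most $2D\ell_e$ along each edge $e$ and has the following property. If $x$ and $y$ are in a common bundle and $b(x),b(y)\ge\rho(x,y)/5$, then $|f(x)-f(y)|=\Omega(\rho(x,y)/Q^2)$.
\end{lemma}

\begin{proof}
We treat each bundle separately and start with $h=0$. Put $A=4Q$. We go through the scales $s=A^j$ in decreasing order, from above the diameter of $T$ down to the smallest scale used in the last paragraph of this proof. At scale $s$ we add to $h(x)$ an increment from $\{0,s,\dots,(Q-1)s\}$. The \emph{value} of $x$ is the current number $g(x)+h(x)$.

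Delete from the bundle the attaching edges and all edges longer than $Qs/D$. The components are the \emph{clusters} at scale $s$. They have diameter at most $MQs/D\le s$. All vertices of a cluster will receive the same increment. As clusters only split when $s$ decreases, the value is constant on each cluster. A cluster is \emph{active} if its top vertex has $b\ge400Qs$. Inactive clusters receive the increment $0$. Summing geometric series gives $h\le b/100$ and the bound along edges.

Consider an active cluster whose top vertex has $is\le b<(i+1)s$. Its \emph{anchor} is the point with $b=(i-1)s$ on the path from this vertex to the spine, and $i$ is its \emph{index}. Vertices with the same anchor are at most $6s$ apart. They lie in one branch, so their values differ by multiples of $As$.

Vertices with different anchors are at least $2s$ apart if their indices are congruent modulo $4$. Indeed, for equal indices both vertices lie at least $s$ below their anchors, and otherwise their $b$-values differ by at least $2s$. Lemma~\ref{lem:sparse} therefore shows that the vertices of active clusters in any $t$-interval of length $2Qs$ have at most $4K$ anchors.

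For each anchor and each value, take the union of the intervals $[t(x)-Qs,\,t(x)+Qs]$ over all vertices $x$ with this anchor and value. Call its components \emph{blocks}. Along an edge of a cluster, $t$ changes by at most $2Qs$. So every active cluster belongs to a single block, and we assign increments to blocks. Two blocks \emph{conflict} if they intersect and their values differ by less than $Qs$.

Process the blocks in the order of their left endpoints. The earlier blocks that conflict with the current one all contain its left endpoint. They have distinct anchors because $As>2Qs$, so there are at most $4K$ of them. Each rules out at most two increments if we require the new values to differ by at least $s$. Since $Q=8K+1$, an admissible increment exists. After this step, any two intersecting blocks have values at least $s$ apart, whether they were in conflict or not. All later scales change such a difference by at most $Qs/(A-1)\le s/3$.

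Finally, let $x\ne y$ be as in the statement, and take the largest scale $s\le\rho(x,y)/(2500Q)$. Both vertices are in active clusters, with different anchors. If their blocks are disjoint, then $|t(x)-t(y)|>2Qs$. Otherwise their final values differ by at least $2s/3$. By~\eqref{eq:shear}, $|f(x)-f(y)|\ge s/3=\Omega(\rho(x,y)/Q^2)$.
\end{proof}

\noindent It remains to combine the three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
The map $f$ of~\eqref{eq:f} is $4D$-Lipschitz. Let $x\ne y$ and write $r=\rho(x,y)$. If one vertex is an ancestor of the other, then $|t(x)-t(y)|\ge Dr$. Assume that this is not the case.

Suppose that $x$ and $y$ are not in a common bundle. Take $i$ and $c\ge0$ from Lemma~\ref{lem:dir}(ii). The linear functional $z\mapsto z_i-(c+\frac14)z_0/D$ has norm at most $2$. Its composition with $\varphi$ decreases at rate at least $\frac14$ along one of the two paths and increases at rate at least $\frac14$ along the other. Hence $|\varphi(x)-\varphi(y)|\ge r/8$. Since $b(x)+b(y)\le r$, the correction $h$ changes this by at most $r/100$.

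Suppose that $x$ and $y$ are in a common bundle. Let $\sigma$ be the length that the path between them spends on the spine. If $\sigma\ge r/10$, then $|g(x)-g(y)|\ge r/20$ and $b(x)+b(y)\le r$. So~\eqref{eq:shear} gives $|f(x)-f(y)|\ge r/50$.

If $\sigma<r/10$, the rest of the path consists of descending parts of lengths $a_x\le b(x)$ and $a_y\le b(y)$, with $a_x+a_y>0.9r$. If $a_x<r/5$, then
\[
t(y)-t(x)\ge D(a_y-2a_x-\sigma)>Dr/5,
\]
and the case $a_y<r/5$ is symmetric. Otherwise Lemma~\ref{lem:lanes} applies.

In all cases $|f(x)-f(y)|=\Omega(r/Q^2)$. The distortion is $O(DQ^2)=O(n^{1/d}L^{6+4/d})$.
\end{proof}

\section{Embedding minor-free graphs}\label{sec:minor}

In a tree, the order of the branches prevents crossings. For more general graphs we rely on general position instead. A \emph{$\Lambda$-chain} is a sequence of points in which consecutive points are at distance at most $\Lambda$. A map $P\colon X\to\R^q$ is \emph{$\gamma$-light} if it is $1$-Lipschitz and, for every $\Lambda>0$, every $\Lambda$-chain whose image has diameter at most $\Lambda$ has itself diameter at most $\gamma\Lambda$. Theorem~\ref{thm:minor} is a consequence of the following statement.

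\begin{theorem}\label{thm:light}
Let $q\ge1$, $d\ge2q+1$ and $0<\eps<1$. There is $\tau\in(0,\eps/8)$, depending only on $d$ and $\eps$, such that the following holds for every fixed $m$ and all large $n$. Every $n$-point set $X\subset\R^m$ with an $n^\tau$-light map to $\R^q$ embeds into $\R^d$ with distortion at most $n^{1/d+\eps}$.
\end{theorem}

\paragraph{From graphs to light maps.}
A metric space has \emph{Nagata dimension at most $q$ with constant $c$} if, for every $s>0$, it is a union $U_0\cup\dots\cup U_q$ in which each $U_i$ consists of parts of diameter at most $cs$ that are more than $s$ apart. Liu~\cite{Liu} proved that weighted $\Gamma$-minor-free graphs have this property with $q=2$, and with $q=1$ if $\Gamma$ is planar, where $c$ depends only on $\Gamma$. The next lemma is David's. We include a proof to make the uniformity of the constant explicit.

\begin{lemma}[\cite{Dav}]\label{lem:david}
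Let $(X,\rho)$ be finite and of Nagata dimension at most $q$ with constant $c$, and let $0<\theta<1$. Then $(X,\rho^\theta)$ has a $\gamma$-light map to $\R^q$, where $\gamma$ depends only on $c$ and $\theta$.
\end{lemma}

\begin{proof}
For the cover at scale $s$, put $a_i(x)=\max\{0,1-3\rho(x,U_i)/s\}$ and
\[
\Phi_s=s^\theta(a_1-a_0,\dots,a_q-a_0).
\]
Then $|\Phi_s|\le s^\theta$, and $\Phi_s$ is $6s^{\theta-1}$-Lipschitz for $\rho$. Fix a point $x_*$ and a large constant $A$, and let $\Phi=\sum_{j\in\Z}(\Phi_{A^j}-\Phi_{A^j}(x_*))$. Summing two geometric series shows that $\Phi$ is $c_0$-Lipschitz for $\rho^\theta$, with a constant $c_0\ge1$. We claim that $\Phi/c_0$ is light.

Take a $\Lambda$-chain for $\rho^\theta$ that starts at $x_0$ and on which $\Phi$ varies by at most $c_0\Lambda$. Let $s$ be the least power of $A$ with $s^\theta\ge7c_0\Lambda$. The steps of the chain have $\rho$-length at most $s/3$. Suppose that the chain gets further than $(c+1)s$ from $x_0$, and stop it when this first happens.

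On the stopped chain, the terms of $\Phi$ other than $\Phi_s$ differ from their values at $x_0$ by a total of at most
\[
\sum_{i\ge1}2s^\theta A^{-i\theta}+\sum_{i\ge1}6(c+2)s^\theta A^{-i(1-\theta)}\le s^\theta/6,
\]
provided that $A$ is large. So $\Phi_s$ changes by less than $s^\theta/3$, and every difference $a_i-a_l$ changes by less than $2/3$.

Let $x_0\in U_i$. At every point of the chain some $a_l$ equals $1$, and hence $a_i>0$. Thus the chain stays within $s/3$ of $U_i$. By the bound on its steps, it stays within $s/3$ of a single part, a contradiction. Its $\rho^\theta$-diameter is therefore $O(s^\theta)=O(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor} from Theorem~\ref{thm:light}]
We may assume $\eps<1$. Let $\rho$ be the metric of the graph, and put $\theta=1-\tau$. Let $\rho'$ be the metric of the same graph after each edge length has been raised to the power $1/\theta$. Shortest paths have fewer than $n$ edges, so H\"older's inequality gives $n^{-\tau}\rho\le(\rho')^\theta\le\rho$. By Liu's theorem and Lemma~\ref{lem:david}, the metric $(\rho')^\theta$ has an $O(1)$-light map to $\R^q$.

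By~\cite{Mat}, this metric has a noncontracting embedding into $\R^m$ with Lipschitz constant $\Delta=O(n^{2/m}\log^{3/2}n)$. On the image, the same map to $\R^q$ is $O(\Delta)$-light. For $m>4/\tau$ it is $n^\tau$-light, and Theorem~\ref{thm:light} applies. The total distortion is at most $n^{1/d+\eps+2\tau}$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\paragraph{Overview of the construction.}
We now prove Theorem~\ref{thm:light}. The first $q$ coordinates of the embedding are a bent version $P$ of the light map. For $z\in\R^q$ and $\Lambda>0$ we call
\[
S(z,\Lambda)=\{x\in X:|P(x)-z|\le3\Lambda\}
\]
a \emph{slab}. We partition every slab into groups, so that a group meets few groups of any thinner slab. The other $k:=d-q\ge q+1$ coordinates are built scale by scale. Each iteration first spreads the groups at random and then removes the remaining collisions.

Fix $\kappa\in[k-1,k)$ with $1/(\kappa+q)\le1/d+\eps/4$, and put
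\[
\omega=n^\tau,\qquad E=n^{1/(\kappa+q)},\qquad D=64\omega^2E,\qquad A=n^{\eps/(8d)},\qquad B=A^{(k-\kappa)/(2k)}.
\]
We call a quantity \emph{small} if it is at most $\omega^{O(1)}$, with an exponent that depends only on $d$ and $\eps$. Constants that depend on $m$, and powers of $\log n$, are at most $\omega$ for large $n$. We choose $\tau$ last, so that $D\le n$ and the finitely many small quantities below are at most $\sqrt B$.

We need partitions of unity that ignore very short distances. This standard device limits the number of scales that affect a given pair.

\begin{lemma}\label{lem:tents}
Let $Y\subset\R^p$ have at most $n$ points, and let $s>0$. There are functions $\phi_v\colon Y\to[0,1]$, $v\in s\Z^p$, with sum $1$ such that
\begin{enumerate}[(i)]
\item at most $2^p$ of them are nonzero at any $y$, and $\phi_v(y)>0$ implies $|y-v|<2s$;
\item $\sum_v|\phi_v(y)-\phi_v(y')|\le2p\,|y-y'|/s$, and this sum is zero if $|y-y'|\le s/(2n)$.
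\end{enumerate}
\end{lemma}

\begin{proof}
Sort the $i$th coordinates of the points, and contract every gap of length at most $s/(2n)$ while keeping the smallest coordinate fixed. This defines a $1$-Lipschitz map $\psi_i$ that moves each coordinate by at most $s/2$. Take $\phi_v(y)=\prod_i\max\{0,1-|\psi_i(y_i)-v_i|/s\}$.
\end{proof}

\begin{lemma}\label{lem:sparse2}
There is a $1$-Lipschitz map $P\colon X\to\R^q$ with the following properties.
\begin{enumerate}[(i)]
\item Every $\Lambda$-chain in a slab $S(z,\Lambda)$ has diameter at most $\omega^2\Lambda$.
\item Let $Y$ be the set of points of $X$ in a ball centered at a point of $X$. If $Z\subseteq Y$ has pairwise distances at least $s$ and $\diam P(Z)\le s/D$, then $|Z|\le\omega^{3q+1}(1+|Y|/D^q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_0$ be the given $\omega$-light map. For every power of two $s\le\diam X$, take the functions $\phi_{s,v}$ of Lemma~\ref{lem:tents} for $X\subset\R^m$, and independent uniform vectors $g_{s,v}\in[-s,s]^q$. Put
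\[
P_1=\omega^{-2}\sum_s\sum_v\phi_{s,v}\,g_{s,v},\qquad P=\tfrac12(P_0+P_1).
\]
For a pair at distance $r$, the scales $s\le r$ contribute $O(r)$ to the double sum. Each scale between $r$ and $2nr$ contributes at most $2mr$, and larger scales contribute nothing. So $P_1$ is $1/(2\omega)$-Lipschitz, and $P$ is $1$-Lipschitz.

On a $\Lambda$-chain of diameter $r$ in $S(z,\Lambda)$, the map $P_0$ varies by at most $\Lambda'=12\Lambda+r/(2\omega)$. The chain is also a $\Lambda'$-chain, so $r\le\omega\Lambda'$. Hence $r\le24\omega\Lambda$, which proves~(i).

For~(ii), let $Z$ consist of $j+1$ points with minimum distance $\delta$. Let $s'$ be the power of two in $(\delta/8,\delta/4]$. Each point of $Z$ depends with weight at least $2^{-m}$ on a vector $g_{s',v}$ that affects no other point of $Z$. Fix all other vectors. The images of the points are then independent and uniform in cubes of side at least $2^{-m}s'/\omega^2$. Comparing volumes gives
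\[
\Pr[\diam P(Z)\le\delta/D]\le(\omega^3/D)^{qj}.
\]
The expected number of such subsets of a given $Y$ is at most $n\,(|Y|\omega^{3q}/D^q)^j/j!$. This is at most $n^{-3}$ once $j\ge2e|Y|\omega^{3q}/D^q$ and $j\ge4\log_2n$. There are at most $n^2$ sets $Y$, so some choice of $P$ satisfies~(ii).
\end{proof}

The sparsity of the slabs is used only through the next lemma, whose proof we defer to the end of the section.

\begin{lemma}\label{lem:groups}
Every slab $S(z,\Lambda)$ has a partition $\G(z,\Lambda)$ into \emph{groups} such that
\begin{enumerate}[(i)]
\item two points of the slab at distance at most $\Lambda$ are in the same group;
\item every group has diameter at most $D\Lambda$;
\item for all $z'$ and $\lambda$, a group of $\G(z,\Lambda)$ meets at most $\omega^{3q+2}(1+\Lambda/\lambda)^\kappa$ groups of $\G(z',\lambda)$.
\end{enumerate}
\end{lemma}

\paragraph{Layers and strands.}
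From here until the proof of Lemma~\ref{lem:groups}, hidden constants depend only on $d$ and $\eps$. Put $\Lambda_j=A^{-j}\diam X$ and $r_j=B\Lambda_{j+1}$. A \emph{$j$-group} is a member of some partition $\G(z,\Lambda_j)$. A \emph{layer} of level $j$ and size $s\le\Lambda_j$ is a map
\[
\Psi(x)=\sum_{v\in s\Z^q}\phi_v(P(x))\,\xi(v,G_v(x)),\qquad \xi(v,G)\in[-s,s]^k.
\]
Here the $\phi_v$ come from Lemma~\ref{lem:tents} for $P(X)$, and $G_v(x)$ is the group of $\G(v,\Lambda_j)$ that contains $x$. At level $j$ we use a layer $\Psi_j$ of size $\Lambda_j$ and a layer $\Psi'_j$ of size $r_j$. Define
\[
F_j=(P,\ \Psi_0+\Psi'_0+\dots+\Psi_j),\qquad F'_j=F_j+(0,\Psi'_j).
\]
The sizes decrease geometrically, and only $O(1)$ of them lie in any range $[r,4nr]$.

These maps are $O(1)$-Lipschitz for every choice of the vectors $\xi$. To see this, let $|x-y|=r$. Layers of size below $r$ contribute $O(r)$ in total. In a layer of size $s\ge r$, consider any $v$ with positive weight at $P(x)$ or $P(y)$. Both points lie in the slab of $v$, and they lie in the same group by Lemma~\ref{lem:groups}(i). So this layer contributes at most $2qr$, and nothing if $s\ge2nr$.

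Now let $F$ be $F_j$ or $F'_j$, and let $r$ be at most half the size of its last layer. Consider a set $U=\{x:|P(x)-z|\le r\}$. In each layer only $O(1)$ lattice points $v$ have positive weight somewhere on $P(U)$, and $U$ is contained in the slab of each of them. Call $x,y\in U$ equivalent if $G_v(x)=G_v(y)$ for all these $v$, in all layers of $F$. The equivalence classes are the \emph{strands} of $U$. They do not depend on the vectors $\xi$.

\begin{lemma}\label{lem:strands}
The image of a strand under $F$ has diameter $O(r)$. A $j$-group meets a small number of strands.
\end{lemma}

\begin{proof}
On a strand, a layer of size $s$ varies by at most $4qr$, and not at all if $s\ge4nr$. This gives the first claim.

Let $G$ be a $j$-group. A layer of level $i$ with $\Lambda_i\ge D\Lambda_j$ does not split $G\cap U$, by Lemma~\ref{lem:groups}(i) and~(ii). The $O(1)$ other layers involve $O(1)$ partitions in total, each with $\Lambda_i\ge\Lambda_j$. By Lemma~\ref{lem:groups}(iii), each of them splits $G\cap U$ into a small number of parts.
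\end{proof}

\paragraph{A single iteration.}
Let $K_0$ be a constant with $B^{K_0}\ge n^3$, and put $K=2^dK_0$. We choose $\Psi_j$ and then $\Psi'_j$ so that the following two statements hold.
\begin{enumerate}
\item[$(\mathrm L_j)$] The preimage under $F_j$ of any cube of radius $r_j$ is covered by at most $K$ $j$-groups.
\item[$(\mathrm S_j)$] If $|x-y|>D\Lambda_j$, then $|F'_j(x)-F'_j(y)|\ge10\Lambda_{j+1}$.
\end{enumerate}
Since $\Lambda_0=\diam X$, every nonempty slab $S(z,\Lambda_0)$ is a single group. So $(\mathrm L_0)$ holds with $\Psi_0=0$.

\begin{lemma}\label{lem:load}
If $(\mathrm L_{j-1})$ holds, then for every $\Psi'_{j-1}$ there is a layer $\Psi_j$ that satisfies $(\mathrm L_j)$.
\end{lemma}

\begin{proof}
Choose the vectors of $\Psi_j$ independently and uniformly. Tile $\R^d$ with half-open cubes of radius $r=r_j$. Only $O(nA^k)=O(n^2)$ tiles can be reached by the image of a point. Fix such a tile, with center $(z,w)$, and let
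\[
W=\{x: |P(x)-z|\le r,\ |F'_{j-1}(x)-(z,w)|\le\Lambda_j+r\}.
\]
Only points of $W$ can land in the tile. The set $F_{j-1}(W)$ lies within $2r_{j-1}$ of $(z,w)$. So $W$ is covered by $2^dK$ groups of level $j-1$.

By Lemma~\ref{lem:tents} and because $r/\Lambda_j=B/A$ tends to zero, some $v\in\Lambda_j\Z^q$ has weight at least $2^{-q-1}$ on all of $P(W)$. By Lemma~\ref{lem:groups}(iii), the number of groups $G\in\G(v,\Lambda_j)$ that meet $W$ is at most $A^\kappa$ times a small factor. Fix all vectors other than the $\xi(v,G)$. The events that a point of $W\cap G$ lands in the tile are then independent for different $G$.

By Lemma~\ref{lem:strands}, each $W\cap G$ is covered by a small number of strands. One strand sends a point of $W$ to the tile only if a fixed point of $W$ in that strand lands within $O(r)$ of the tile. This has probability $O((B/A)^k)$. Hence the probabilities of the events sum to at most a small multiple of
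\[
A^\kappa(B/A)^k=B^{-k},
\]
which is at most $1/B$. The probability that $K_0$ or more of them occur is at most $B^{-K_0}\le n^{-3}$. So for some choice of $\Psi_j$, every tile receives points from fewer than $K_0$ groups. Any cube of radius $r$ meets at most $2^d$ tiles.
\end{proof}

\begin{lemma}\label{lem:fix}
If $(\mathrm L_j)$ holds, then there is a layer $\Psi'_j$ that satisfies $(\mathrm S_j)$.
\end{lemma}

\begin{proof}
Put $r=r_j$ and $t=10\Lambda_{j+1}=10r/B$. For $z\in t\Z^q$, consider the strands of $U_z=\{x:|P(x)-z|\le2t\}$ with respect to $F'_j$. By Lemma~\ref{lem:strands}, both $F_j$ and $F'_j$ vary by at most $ct$ on a strand, for a constant $c$.

Call a pair of strands of one $U_z$ \emph{critical} if they contain points $x$ and $y$, respectively, with $|x-y|>D\Lambda_j$ and $|F_j(x)-F_j(y)|\le3r$. Fix such points for every critical pair. Choose the vectors of $\Psi'_j$ independently and uniformly. The \emph{bad event} of a critical pair is $|F'_j(x)-F'_j(y)|\le(2c+1)t$.

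Some vector $\xi(v,G)$ has weight at least $2^{-q}$ in $\Psi'_j(x)$. By Lemma~\ref{lem:groups}(ii) we have $y\notin G$, so this vector does not occur in $\Psi'_j(y)$. Hence the bad event has probability $O((t/r)^k)=O(B^{-k})$.

Each bad event depends on at most $2^{q+1}$ vectors. We count the events that depend on a given vector $\xi(v,G)$. The point $z$ is within $3r$ of $v$, which leaves $O(B^q)$ choices. One of the two strands meets $G$, which leaves a small number of choices. The other strand has a point whose image under $F_j$ is within $4r$ of the image of a fixed point of the first strand. By $(\mathrm L_j)$ it meets one of $O(K)$ specific $j$-groups, so it also has a small number of choices.

Thus every bad event is independent of all but a small multiple of $B^q$ others. Because $k\ge q+1$, the Lov\'asz local lemma~\cite{EL} yields a choice for which no bad event occurs.

Let $|x-y|>D\Lambda_j$. If $|P(x)-P(y)|\ge t$, or if $|F_j(x)-F_j(y)|>3r$, then $|F'_j(x)-F'_j(y)|\ge t$ holds for every choice of $\Psi'_j$. Otherwise $x$ and $y$ lie in a critical pair of strands of some $U_z$. Their images are then at least $(2c+1)t-2ct=t$ apart.
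\end{proof}

\paragraph{Analysis of the construction.}
Apply Lemmas~\ref{lem:load} and~\ref{lem:fix} alternately until $D\Lambda_J$ is below the smallest distance in $X$. Put $f=F'_J$. This map is $O(1)$-Lipschitz.

Given $x\ne y$, let $j$ be the least index with $|x-y|>D\Lambda_j$. Then $1\le j\le J$ and $|x-y|\le DA^2\Lambda_{j+1}$. The layers of levels beyond $j$ move each point by at most $2\Lambda_{j+1}$. So $(\mathrm S_j)$ gives
\[
|f(x)-f(y)|\ge6\Lambda_{j+1}\ge\frac{6\,|x-y|}{DA^2}.
\]
The distortion is $O(DA^2)$, which is at most $n^{1/d+\eps}$. This establishes Theorem~\ref{thm:light}, subject to Lemma~\ref{lem:groups}.

\paragraph{Proof of Lemma~\ref{lem:groups}.}
Hidden constants may now depend on $m$. Let $\mu(x,u)$ be the number of points of $X$ within distance $u$ of $x$, and put
\[
\nu(x,u)=\max\{\mu(x,u),D^q\},\qquad
R(x,u)=\sup_{0<w\le u}\,w\left(\frac{\nu(x,u)}{\nu(x,w)}\right)^{1/\kappa}.
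\]
The lower limit $D^q$ reflects that a ball with fewer points usually misses a thin slab altogether. Since $n/D^q\le E^\kappa$, we have $u\le R(x,u)\le Eu$. Both $R(x,u)$ and $R(x,u)/\nu(x,u)^{1/\kappa}$ are nondecreasing in $u$.

Split $S(z,\Lambda)$ into its components under $\Lambda$-chains. By Lemma~\ref{lem:sparse2}(i) they have diameter at most $\delta:=\omega^2\Lambda$. Choose a representative $x_C$ in every component $C$. The \emph{scale} of $C$ is the largest power of two $s$ with $R(x_C,s)\le D\Lambda$. As $R(x_C,32\delta)\le32E\delta\le D\Lambda$, we have $16\delta<s\le D\Lambda$. In particular, only $O(\log n)$ scales occur.

Put two components in the same group if they have the same scale $s$ and their representatives lie in the same cell of the grid $(s/8)\Z^m$. A group of scale $s$ has diameter at most $s/4$. Hence~(i) and~(ii) hold. Moreover, a cube of side $O(s)$ meets only $O(1)$ groups of scale $s$ from one partition.

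Let $x$ and $y$ lie in one component, and let $u\ge\delta$. Then $\nu(y,u)\le\nu(x,2u)$, and $\nu(y,w)\ge\nu(x,w/2)$ for $w\ge2\delta$. Treating $w\le2\delta$ and $w>2\delta$ separately, we get
\[
R(y,u)\le\max\{2E\delta,\ 2R(x,2u)\},\qquad\text{where } 2E\delta=D\Lambda/32.
\]
Apply this in both directions to $x_C$ and any $y\in C$. By the maximality of $s$, every point $y$ in a group of scale $s$ satisfies
\begin{equation}\label{eq:R}
R(y,s/2)\le2D\Lambda\qquad\text{and}\qquad R(y,4s)>D\Lambda/2.
\end{equation}

To prove~(iii), fix $G\in\G(z,\Lambda)$ of scale $s$, and fix one of the $O(\log n)$ scales $s'$ of $\G(z',\lambda)$. From each group of scale $s'$ in $\G(z',\lambda)$ that meets $G$, select one point $y\in G$. If $s'\ge s/16$, there are only $O(1)$ selected points. So assume $s'<s/16$. Using~\eqref{eq:R} for both partitions, every selected point satisfies
\begin{equation}\label{eq:mass}
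\frac{\nu(y,4s')}{\nu(y,s/2)}\ge\left(\frac{R(y,4s')}{R(y,s/2)}\right)^{\kappa}\ge\left(\frac{\lambda}{4\Lambda}\right)^{\kappa}.
\end{equation}

First consider the selected points with $\mu(y,4s')\ge D^q$. Let $N$ be the number of points of $X$ within distance $s/4$ of $G$. Then $\nu(y,s/2)\ge N$. By~\eqref{eq:mass}, the ball of radius $4s'$ around $y$ contains at least $(\lambda/4\Lambda)^\kappa N$ of these $N$ points. Each point lies in $O(1)$ such balls. So there are $O((\Lambda/\lambda)^\kappa)$ selected points of this kind.

Now consider the selected points with $\mu(y,4s')<D^q$. For these, $R(y,4s')=4s'$, so~\eqref{eq:R} gives $s'>D\lambda/8$. They all lie in $S(z',\lambda)$, so their images under $P$ have diameter at most $6\lambda<48s'/D$. A constant fraction of them are pairwise at least $48s'$ apart. They all lie in the ball of radius $s/2$ around any one of them, and by~\eqref{eq:mass} this ball contains at most $(4\Lambda/\lambda)^\kappa D^q$ points. Lemma~\ref{lem:sparse2}(ii) bounds their number by $O(\omega^{3q+1}(1+\Lambda/\lambda)^\kappa)$.

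Summing over $s'$ proves~(iii). \qed

\section{Conclusions}

We have determined the exponent of the worst-case distortion in fixed dimension for weighted trees when $d\ge2$, for bounded treewidth when $d\ge3$, and for minor-free graphs when $d\ge5$. In each case the packing bound for a star is the only polynomial obstruction. The second proof uses excluded minors only to obtain a light map, so it applies to any other class of metrics that has one.

The tree embedding has a single random step, the choice of the stretches, and this step succeeds with probability at least $1/2$. An explicit choice, in the spirit of the explicit directions of~\cite{HKM}, would make the construction deterministic.

Two gaps remain. For planar graphs in $\R^3$ and $\R^4$ the general position argument of Lemma~\ref{lem:fix} is not available, and we do not know whether the exponent is still $1/d$. For trees, our bound exceeds the lower bound by a polylogarithmic factor. Does every weighted tree on $n$ vertices embed into $\R^d$ with distortion $O(n^{1/d})$?

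\begin{thebibliography}{99}
\bibitem{AKP} N.~Alon, M.~Katchalski and W.~R.~Pulleyblank. Cutting disjoint disks by straight lines. \emph{Discrete Comput. Geom.} 4 (1989), 239--243.
\bibitem{BMMV} R.~Babilon, J.~Matou\v{s}ek, J.~Maxov\'a and P.~Valtr. Low-distortion embeddings of trees. \emph{J. Graph Algorithms Appl.} 7 (2003), 399--409.
\bibitem{BCIS} M.~B\u{a}doiu, J.~Chuzhoy, P.~Indyk and A.~Sidiropoulos. Embedding ultrametrics into low-dimensional spaces. In \emph{Proc. 22nd Symposium on Computational Geometry}, 2006.
\bibitem{BDHM} M.~Bateni, E.~D.~Demaine, M.~Hajiaghayi and M.~Moharrami. Plane embeddings of planar graph metrics. \emph{Discrete Comput. Geom.} 38 (2007), 615--637.
\bibitem{CK} J.~Cheeger and B.~Kleiner. Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$. \emph{Geom. Funct. Anal.} 23 (2013), 96--133.
\bibitem{Dav} G.~C.~David. A non-injective Assouad-type theorem with sharp dimension. arXiv:2301.06467.
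\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, North-Holland, 1975, 609--627.
\bibitem{GG} M.~Gromov and L.~Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. \emph{Duke Math. J.} 161 (2012), 2549--2603.
\bibitem{Gup} A.~Gupta. Embedding tree metrics into low-dimensional Euclidean spaces. \emph{Discrete Comput. Geom.} 24 (2000), 105--116. Preliminary version in STOC 1999.
\bibitem{HKM} M.~Hoffmann, V.~Kusters and T.~Miltzow. Halving balls in deterministic linear time. arXiv:1405.1894.
\bibitem{Liu} C.-H.~Liu. Assouad--Nagata dimension of minor-closed metrics. \emph{Proc. London Math. Soc.}, 2025.
\bibitem{Mat} J.~Matou\v{s}ek. Bi-Lipschitz embeddings into low-dimensional Euclidean spaces. \emph{Comment. Math. Univ. Carolin.} 31 (1990), 589--600.
\bibitem{MS} J.~Matou\v{s}ek and A.~Sidiropoulos. Inapproximability for metric embeddings into $\R^d$. \emph{Trans. Amer. Math. Soc.} 362 (2010), 6341--6365.
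\bibitem{NN} A.~Naor and O.~Neiman. Assouad's theorem with dimension independent of the snowflaking. \emph{Rev. Mat. Iberoam.} 28 (2012), 1123--1142.
\bibitem{ST} D.~D.~Sleator and R.~E.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26 (1983), 362--391.
\end{thebibliography}

\end{document}
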